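# The complexity of decision tree induction: the agnostic setting

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study how much time is needed to fit a decision tree to a monotone function under the uniform distribution. Assuming the randomized exponential time hypothesis, the answer is $s^{\tilde\Theta(\log\log s)}$, where $s$ is the size of the trees that the learner competes with. Our contribution is the lower bound. It holds even if the target is $0.01$-close to a size-$s$ tree, the learner has membership queries, and any tree of size $\mathrm{poly}(s)$ and error $0.49$ is accepted. Thus the almost-polynomial algorithm of Blanc, Lange, Qiao, and Tan is essentially optimal, and no polynomial-time algorithm that outputs decision trees has an agnostic guarantee.

## 1 Introduction

Algorithms such as ID3, C4.5, and CART build a decision tree for a target $f:\{0,1\}^n\to\{0,1\}$ that need not be a small tree itself. The guarantee one would like is the *agnostic* one: output a tree of error at most $\mathrm{opt}_s+\varepsilon$, where $\mathrm{opt}_s$ is the least error of a tree with $s$ leaves. We ask what this guarantee costs in a very benign setting: uniform inputs, monotone targets, and constant $\varepsilon$.

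**Known algorithms.** Blanc, Lange, and Tan [BLT20] proved that top-down heuristics meet the guarantee for monotone $f$ once their tree has size $s^{O((\log s)/\varepsilon^2)}$. They also gave a monotone $f$ with $\mathrm{opt}_s\le0.01$ on which these heuristics need size $s^{\tilde\Omega(\log s)}$ to reach error $0.49$.

Other algorithms do much better. Blanc, Lange, Qiao, and Tan [BLQT21] find a size-$s$ tree of error $\mathrm{opt}_s+\varepsilon$ in time $\tilde O(n^2)\cdot(s/\varepsilon)^{O(\log((\log s)/\varepsilon))}$. They use random examples if $f$ is monotone and membership queries otherwise. For constant $\varepsilon$ the running time is $\mathrm{poly}(n)\cdot s^{O(\log\log s)}$, and they asked whether it can be made polynomial.

**Our contributions.** We show that in the agnostic setting the exponent $\log\log s$ is inherent.

1. Our lower bound applies to all algorithms, including those with membership queries. That of [BLT20] concerns top-down heuristics only.
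2. It holds for the uniform distribution, monotone targets, and constant error. We know of no earlier superpolynomial bound for query algorithms under the uniform distribution at constant error, even for arbitrary targets.
3. It allows hypotheses of any polynomial size.

**Theorem 1 (Main result; informal).** *Assume the randomized exponential time hypothesis. Given query access to a monotone $f$ with $\mathrm{opt}_s\le0.01$, finding a tree of size $\mathrm{poly}(s)$ and error $0.49$ takes time $s^{\tilde\Omega(\log\log s)}$.*

The theorem says nothing about the realizable case $\mathrm{opt}_s=0$; see Section 5.

**The idea.** We must hide a witness of about $D\log D$ bits in a tree of depth $D=\log s$. A path sees only $D$ bits, so the witness has to be stored in the *names* of the variables that it queries. The difficulty is that a function cannot tell which of its variables were queried.

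We treat the tree as a prover and part of its random input as an oracle. Each witness word, of about $\log D$ bits, names a block of the oracle. The prover reads that block and commits to a much shorter tag that the block matches. Many blocks match the tag, but the prover cannot afford to find a second one for more than a few words. The known match leaves a small statistical excess, which a verifier can detect. This gives an interactive proof shorter than its witness (Section 4). We then build a monotone function that can be evaluated cheaply only by carrying out this proof (Section 2).

### 1.1 Formal statements of our results

The *size* of a graph is its number of vertices plus its number of edges. The randomized exponential time hypothesis (ETH) implies that no randomized algorithm decides 3-colorability of size-$N$ graphs in time $2^{o(N)}$ [IPZ01]. Errors are always measured under the uniform distribution.

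**Theorem 2 (The reduction).** *Fix constants $C\ge1$ and $\eta\in(0,\frac12)$. In time $2^{O(N^{0.05})}$ one can map a graph $G$ of size $N$ to a monotone circuit $f$ and an integer $D$ with*
$$\frac N{\log N}\le D\le\frac{N(\log\log N)^{O(1)}}{\log N},$$
*such that for large $N$:*

- *if $G$ is 3-colorable, some tree of depth $D$ has error at most $\eta$ with respect to $f$;*
- *otherwise, every tree of depth $CD$ has error at least $\frac12-\eta$.*

**Theorem 1 (Formal version).** *Assume randomized ETH. For every $C$ there is a $C'$ such that no algorithm running in time*
$$\mathrm{poly}(n)\cdot s^{\log\log s/(\log\log\log s)^{C'}}$$
*solves the following problem with probability $2/3$. Given $s\ge n$ and query access to a monotone $f$ with $\mathrm{opt}_s\le0.01$, output a tree of size at most $s^C$ and error at most $0.49$.*

*Proof of Theorem 1 assuming Theorem 2.* Apply Theorem 2 with $C+1$ and $\eta=0.005$. Run the algorithm with $s=2^D$ for its allotted time. If $G$ is 3-colorable then $\mathrm{opt}_s\le0.01$, so its guarantee applies.

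In a tree of size $s^C$, at most a $2^{-D}$ fraction of inputs go below depth $(C+1)D$. So if $G$ is not 3-colorable, every such tree has error at least $0.495-o(1)$. Sampling distinguishes the two cases. Since $D\log D\le N(\log\log N)^{O(1)}$, the total time is $2^{o(N)}$ when $C'$ is large. ∎

A polynomial-time algorithm can only output a tree of polynomial size. Hence:

**Corollary 3.** *Under randomized ETH, no $\mathrm{poly}(n,s)$-time query algorithm outputs a decision tree, of any size, with error $0.49$ for every monotone $f$ with $\mathrm{opt}_s\le0.01$.*

### 1.2 Related work

Under the uniform distribution, decision trees are *improperly* agnostically learnable with queries in polynomial time [GKK08]. Corollary 3 therefore separates proper from improper learning in this model.

**Hardness under adversarial distributions.** The closest lower bounds are due to Koch, Strassle, and Tan, following [ABFKP08]. They proved an $n^{\tilde\Omega(\log\log s)}$ bound under randomized ETH for proper learning from random examples [KST23a], and NP-hardness of proper learning with queries [KST23b]. Both are distribution-free results in which the reduction chooses the input distribution. Despite its similar form, the first bound does not constrain the algorithm of [BLQT21]. Vardi [Var26] gives cryptographic lower bounds for improper PAC learning from random examples.

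**Borrowed techniques.** Our games are variants of interactive oracle proofs [BCS16, RRR16], and committing by hashing is familiar from Kilian's arguments [Kil92]. Lemma 15 combines sumcheck [LFKN92] with the interleaved-code test of [RVW13, AHIV17]. Lemma 16 composes decodable PCPs in the manner of [DH13]. Decoding a cover by sampling from lists follows [LY94], and the planted path of Section 2 is the size-biasing method of [LPP95].

### 1.3 Preliminaries

Logarithms are base 2. From now on, asymptotic notation refers to $N\to\infty$, and *w.h.p.* means with probability $1-o(1)$. We write $\hat O(k)$ for $k(\log\log N)^{O(1)}$. Size parameters are silently rounded to integers, and to powers of two where divisibility matters.

**Fact 4 (Codes and expanders [Spi96, ABNNR92]).** *The following can be constructed in polynomial time.*

1. *Systematic binary linear codes with constant rate, relative distance $\delta_0>0$, and linear-size encoding circuits. The same generator matrix gives the same distance over any field of characteristic 2.*
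2. *For constants $\alpha,\beta>0$, regular graphs of constant degree on $[m]$ in which any $\alpha m$ vertices have at least $(1-\beta)m$ neighbors.*
3. *For a constant $\beta>0$, codes over a constant alphabet with constant rate and relative distance $1-\beta$. Linear-size circuits encode, recognize codewords, and recover the message from a codeword.*

**Theorem 5 (Decodable PCPs [GMWZ25, Theorem 1.6 and §3.3]).** *For every $\varepsilon>0$ there is an $L_0$ such that for every alphabet $\Sigma_0$ there is a $c_0$ with the following property. From a circuit $\varphi:\Sigma_0^k\to\{0,1\}$ one can construct in polynomial time a randomized decoder. Given $p\in[k]$, it reads two symbols of a proof of length $|\varphi|\log^{c_0}|\varphi|$ over a constant alphabet, and either rejects or outputs a symbol.*

- *If $\varphi(y)=1$, there is a proof on which the decoder always outputs $y_p$.*
- *For every proof there is a list of at most $L_0$ strings accepted by $\varphi$ such that the following has probability at most $\varepsilon$ for uniform $p$: the decoder does not reject, and its output differs from $y_p$ for every $y$ in the list.*

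It is important that $L_0$ does not depend on $\Sigma_0$. The next fact is McDiarmid's inequality, with squared differences summing to at most $wN^{-0.3}$.

**Fact 6.** *Consider a list of conjunctions, each of $w=O(\log\log N)$ distinct uniform bits, with no bit in more than an $N^{-0.3}$ fraction of them. Except with probability $\exp(-N^{0.09})$, the fraction that hold is $(1\pm N^{-0.1})2^{-w}$.*

**Definition 7 (Games).** A *game* for $G$ has $r=O(1)$ rounds and an *oracle* of $\mathrm{poly}(N)$ uniform bits. In each round Merlin sends a message and Arthur replies with a challenge. Merlin is computationally unbounded, but may read at most $N$ oracle bits.

A challenge is a nonempty sequence of *draws*, with $O(N^{0.04})$ draws in the whole game. The $i$-th draw has a fixed number $B_i\in[N^{0.3},N^{0.4}]$ of options and a fixed width $w_i=O(\log\log N)$. The earlier draws assign to each option a *condition*, which is a conjunction of $w_i$ distinct oracle bits. No bit lies in more than an $N^{-0.3}$ fraction of the conditions. An option is *valid* if its condition holds. Arthur announces a uniformly random valid option, or an arbitrary option if none is valid. Draws of width zero are ordinary coin tosses.

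The challenges determine a *test*, which is applied to the messages at the end. The conditions and the test are computable in polynomial time and do not depend on the messages.

**Definition 8 (Local games).** In a *local game* of length $\ell$ and arity $t$, each message lies in $\Sigma^\ell$ for a constant alphabet $\Sigma$. The test is a list of $\ell\log N$ constraints. Each constraint reads a $t$-tuple of message positions, possibly with repeats, and each position is read by at most a $t/\ell$ fraction of the constraints.

The game is *complete* if, whenever $G$ is 3-colorable, a deterministic *honest* strategy reading at most $\ell$ oracle bits per round satisfies all constraints w.h.p. It is *$\varepsilon$-sound* if, whenever $G$ is not 3-colorable, every strategy w.h.p. satisfies at most an $\varepsilon$ fraction of them.

## 2 From games to monotone functions: Theorem 2

We derive Theorem 2 from the following result, which is proved in Sections 3 and 4.

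**Theorem 9 (Games of sublinear length).** *There are absolute constants $r$ and $t$ such that for every $\varepsilon>0$ there is a complete, $\varepsilon$-sound local game with $r$ rounds, arity $t$, and length $N/\log N\le\ell=\hat O(N/\log N)$.*

### 2.1 The function

Set
$$\gamma=\eta/10,\qquad C_0=\lceil14r/\eta\rceil,\qquad K=CC_0/\gamma,\qquad L=8rtK,\qquad\varepsilon=L^{-t}/4,$$
and take the game of Theorem 9. Let $\delta=2^{-t|\Sigma|}/4$. Choose a constant $M$ with $(1-\delta)^M\le\gamma$ and $8r^2tK/M\le\gamma$.

**The schedule.** The function replays the game many times, following the procedure $\mathrm{Run}(1)$.

- $\mathrm{Run}(j)$, for $j\le r$: allocate an *array* for message $j$. Then repeat $M$ times: perform a *challenge step* for round $j$, and call $\mathrm{Run}(j+1)$.
- $\mathrm{Run}(r+1)$: perform $M$ *test steps*.

One repetition of the loop in $\mathrm{Run}(j)$ is a *$j$-phase*. Each $J\in[M]^r$ specifies a *play*, consisting of nested phases, one for each $j$, and the $M$ test steps inside them. The total number $S$ of steps is a constant. Put
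$$\lambda=\log\log N,\qquad\Lambda=\lambda^SM^r\ell,\qquad D=C_0\Lambda.$$

**The skeleton.** We build a rooted tree with one level for each draw of each challenge step, and one level for each test step. The children of a node are the options at that level. Nodes reached at the end of step $a$ are *stage-$a$ nodes*, and the root has stage 0. At any node, the *current* challenge and array for round $j$ are the most recent ones on its path.

- *Arrays.* Suppose an array for message $j$ is allocated at stage $a$. Then every stage-$a$ node gets its own array, made of $\lambda^{S-a}M^{r-j+1}$ copies of $\ell$ *cells*. This is $\Lambda/(\lambda^aM^{j-1})$ cells in all. A cell has one *item* for each symbol of $\Sigma$. An item is the AND of $3\log\log N$ fresh variables.
- *Challenge steps.* The options and conditions are those of the game, given the current earlier challenges. All nodes share one set of oracle variables.
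- *Test steps.* The current challenges determine a test. Fix one of its constraints and a copy of each current array. The constraint then refers to $t$ cells, and an assignment to it is a set of items in those cells. A set of these items is *blocking* if it meets every satisfying assignment.

  An option consists of a constraint, a choice of copies, and a subset of $[t]\times\Sigma$. The subset names a set of items, which we replace by all the items of these cells if it is not blocking. The condition is the AND of the resulting blocking set, padded with fresh variables to width $3t|\Sigma|\log\log N$. The number of options is between $\ell\log N$ and $\hat O(\ell\log N)$.

Let level $i$ have $B_i$ options of width $w_i$. Give each node on this level a *gate*, the AND of $g_i$ fresh variables, and put
$$\mu_i=\prod_{i'\le i}B_{i'}2^{-w_{i'}-g_{i'}}.$$
Choose the $g_i$ in order so that $\mu_i\in[\lambda^a,2\lambda^a)$ if level $i$ ends step $a$, and $\mu_i\in[N^{0.1},2N^{0.1})$ otherwise. Since $B_i2^{-w_i}\ge N^{0.29}$, this is possible with $0\le g_i=O(\log N)$. Write $\mu^{(a)}$ for the value at stage $a$.

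A node is *alive* if all conditions and gates on its path hold. Give each leaf a *prize*: a monotone function of $O(\log N)$ fresh variables that equals 1 with probability $p=(1+o(1))(\ln2)/\mu^{(S)}$. Comparing a binary number with a threshold will do. Finally, let
$$f=1\iff\text{some alive leaf has prize }1.$$
This function is monotone. The skeleton has $O(N^{0.04})$ levels and at most $2^{N^{0.05}}$ nodes, so the construction time and $D$ are as claimed.

### 2.2 Planting a path

Call an input *regular* if, at every internal node, the fraction of valid children is $(1\pm N^{-0.1})2^{-w_i}$, where $i$ is the children's level. By Fact 6 and a union bound, a uniform input is irregular with probability at most $\exp(-N^{0.08})$. Regularity does not depend on gates or prizes.

We use two ways of planting an alive node.

- $P_a$: choose a uniform stage-$a$ node and a uniform input. Set to 1 all variables in the conditions and gates on the node's path.
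- $W$: choose a uniform input. Walk from the root to a leaf, always moving to a uniform valid child, or to any child if none is valid. Set the gate variables on this walk to 1.

In both cases $u_a$ denotes the stage-$a$ node of the path.

**Lemma 10 (Properties of planting).** *Write $\Pr[x]$ for the uniform probability of an input $x$.*

1. *$P_a(u,x)\le\Pr[x]\cdot\mathbf 1[u\text{ alive}]/\mu^{(a)}$.*
2. *For regular $x$ and a leaf $u$, $W(u,x)=(1\pm o(1))\Pr[x]\cdot\mathbf 1[u\text{ alive}]/\mu^{(S)}$.*
3. *On a uniform input, level $i$ has $(1\pm o(1))\mu_i$ alive nodes in expectation, and w.h.p. there are $(1\pm o(1))\mu^{(S)}$ alive leaves.*
4. *The law of $(u_a,x)$ under $W$ is within total variation distance $o(1)$ of $P_a$.*

*Proof.* Part 1 holds because at most $\sum_i(w_i+g_i)$ variables are planted. Part 2 and the expectations in part 3 follow by multiplying over the levels, since $(1\pm N^{-0.1})^{O(N^{0.04})}=1\pm o(1)$. Irregular inputs contribute at most $2^{N^{0.05}}\exp(-N^{0.08})$ to an expectation.

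For a stage-$a$ node $u$, let $Z_u$ be the number of alive leaves under $u$, multiplied by $\mu^{(a)}/\mu^{(S)}$. Fix a regular setting of the non-gate variables, and condition on $u$ being alive. Then $\mathbb E[Z_u]=1\pm o(1)$. Leaves whose last common ancestor is $u$ are independent. Grouping all other pairs by their last common ancestor gives
$$\mathrm{Var}(Z_u)=O\Big(\sum_{\text{levels }i\text{ below }u}\mu^{(a)}/\mu_i\Big)=O(1/\lambda)+\hat O(N^{-0.06})=o(1).$$
Taking $u$ to be the root completes part 3.

For part 4, let $\nu(u,x)=\Pr[x]\cdot\mathbf 1[u\text{ alive},\ x\text{ regular}]/\mu^{(a)}$. This measure has mass $1\pm o(1)$. By part 1, it dominates $P_a$ on regular inputs, and irregular inputs have $P_a$-mass $o(1)$. So $\nu$ is $o(1)$-close to $P_a$. By part 2, the law of $(u_a,x)$ under $W$ is $(1\pm o(1))Z_u\,\nu(u,x)$ on regular inputs. The mean and variance bounds make this $o(1)$-close to $\nu$ too. ∎

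### 2.3 If $G$ is 3-colorable

Consider the query algorithm that explores the alive nodes from the root as follows.

- When an array is allocated, compute the honest message for the current challenges. In every cell, evaluate the item that the message names, stopping at the first 0.
- At a draw of a challenge step, read the conditions and gates of all children.
- At a test step, *abandon* the node if the honest messages violate a constraint. Otherwise each child's blocking set contains an item that has already been evaluated. Fix one such item, and read the child's condition and gate only if that item is 1.
- At a leaf, read the prize.

The algorithm outputs 1 if it finds a prize equal to 1.

**Cost.** An array costs at most 3 expected queries per cell, including the oracle queries. Message $j$ has $M^{j-1}$ allocations in the schedule. By Lemma 10(3), all arrays together cost at most $(6r+o(1))\Lambda$. Challenge steps and prizes cost $O(N^{0.6})$.

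At a test step, conditioning on the node being alive fixes $O(1)$ items to 1 and leaves the others uniform. The honest messages depend only on the node and the oracle. So in expectation the algorithm reads at most a $\log^{-3}N+O(1/\ell)$ fraction of the children, at $O(\log N)$ queries each. All test steps together cost $\hat O(\ell/\log N)$.

The expected total is therefore at most $7r\Lambda$. Stopping after $D$ queries adds error at most $\eta/2$.

**Error.** The unstopped algorithm errs only if an alive leaf below an abandoned node has prize 1. By Lemma 10(2), this has probability at most $o(1)$ plus a constant times the $W$-probability that the walk meets an abandoned node. Under $W$, the oracle and the challenges of each play are distributed as in the game. Completeness and a union bound over the $M^r$ plays show that this probability is $o(1)$. This proves the first part of Theorem 2.

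### 2.4 If $G$ is not 3-colorable

Fix a tree $T$ of depth $CD$. It *touches* an item or a prize when it queries one of its variables. It *discovers* a node when it first queries a gate or prize variable of that node or of a descendant. Nodes on a path are discovered in order, with ties allowed.

**Lemma 11.** *Under $W$, the tree $T$ discovers $u_S$ with probability at most $4\gamma$.*

*Proof of Theorem 2 assuming Lemma 11.* Let $F$ count the alive leaves whose prizes $T$ touches. By Lemmas 10(2) and 11, on a uniform input,
$$\mathbb E\big[pF\cdot\mathbf 1[\text{regular}]\big]\le4\gamma\ln2+o(1).$$
Fix the non-prize variables. W.h.p. they are regular and give $Z=(1\pm o(1))\mu^{(S)}$ alive leaves. Let $f'$ be the OR of the untouched prizes of alive leaves.

A prize is 1 with probability $p$ when it is first touched, so $\Pr[f\ne f']\le\mathbb E[pF]$. Given the path taken in $T$, we have $f'=0$ with probability $(1-p)^{Z-F}$, which is within $pF+o(1)$ of $\frac12$. Hence $T$ has error at least $\frac12-8\gamma\ln2-o(1)\ge\frac12-\eta$. ∎

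### 2.5 Proof of Lemma 11

The $M$ test steps of a play use the same list of blocking sets. The play is *covered* once more than a $1-\delta$ fraction of these sets contain a touched item.

**Claim 12.** *Suppose a play ends at stage $b$. Under $W$, the probability that $T$ discovers $u_b$ before the play is covered is at most $\gamma+o(1)$.*

*Proof.* Stop $T$ as soon as the play is covered. For $b-M\le a\le b$, let $E_a$ be the event that the stopped run discovers $u_a$. Then $E_{a+1}\subseteq E_a$.

For $a<b$, sample $(u_a,x)$ from $P_a$, and independently choose a uniform child $v$ of $u_a$. When the run stops, at least a $\delta-t/\ell$ fraction of the blocking sets are untouched. There are at least $\ell\log N$ children. For at most $CD=o(\ell\log N)$ of them has the run read a padding variable or made a discovery.

So, whatever the run, with probability at least $\delta-o(1)$ it neither reads the condition of $v$ nor discovers $v$. In that case planting the condition and gate of $v$ leaves the run unchanged. This planting turns $P_a$ into $P_{a+1}$, and so
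$$P_{a+1}[E_a\setminus E_{a+1}]\ge(\delta-o(1))\,P_a[E_a].$$
By Lemma 10(4), $W[E_{a+1}]\le(1-\delta)W[E_a]+o(1)$. Now iterate $M$ times. ∎

The *load* of an array is the number of queries made to it, divided by its number of cells. A phase consisting of steps $a+1,\dots,b$ *lasts* from the discovery of $u_a$ until just before that of $u_b$. The *late load* of the $j$-th array of a play counts only the queries made while the play's $j$-phase lasts.

**Claim 13.** *Sample from $W$ and independently choose a uniform play. With probability at least $1-2\gamma-o(1)$, each of its $r$ arrays has load at most $K$ and late load at most $1/(8rt)$.*

*Proof.* Let $Q_a$ be the expected number of queries, on a uniform input, to all arrays allocated at stage $a$. Then $\sum_aQ_a\le CD$. Suppose these arrays are for message $j$. By Lemma 10(1), the expected load of the array of $u_a$ under $P_a$ is at most $Q_aM^{j-1}/\Lambda$.

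A uniform play uses this allocation with probability $M^{-(j-1)}$. By Markov's inequality and Lemma 10(4), some load in the play exceeds $K$ with probability at most
$$\frac{CD}{K\Lambda}+o(1)=\gamma+o(1).$$

The $M$ different $j$-phases that share an array last for disjoint time intervals. If its load is at most $K$, then at most $8rtK$ of them give it late load above $1/(8rt)$. Summing over $j$, this failure has probability at most $8r^2tK/M\le\gamma$. ∎

Suppose Lemma 11 fails. Then for some fixed play $J$, with probability at least $\gamma-o(1)$, the following *good event* occurs:

- $T$ discovers the last node of $J$;
- $J$ is covered by that time;
- the bounds of Claim 13 hold for $J$.

**A strategy for Merlin.** Merlin simulates $W$ and $T$. He uses the game's oracle for the oracle variables and Arthur's challenges for the challenge steps of $J$. He samples everything else himself. To sample one of his own draws, he reads the conditions of all its options. In total he reads $CD+O(N^{0.5})\le N$ oracle bits.

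Let $u_a$ be the node at which the $j$-phase of $J$ begins. To produce message $j$, Merlin runs $T$ until it halts or is about to discover $u_a$. This requires the walk only as far as $u_a$, and hence only Arthur's first $j-1$ challenges. He then picks a uniform copy of the $j$-th array. From each of its cells he sends the symbol of a uniform touched item, or any symbol if there is none.

**Its success.** Complete the simulation, and assume the good event. Choose a constraint and the copies uniformly. Since $J$ is covered, with probability at least $1-\delta2^{t|\Sigma|}=\frac34$ every blocking set for this choice contains a touched item. The untouched items are then not blocking, so some satisfying assignment consists entirely of touched items.

Call a cell *bad* if it has more than $L$ touched items or receives a late query. In each array, at most a $K/L+1/(8rt)=1/(4rt)$ fraction of the cells are bad. Each position is read by at most a $t/\ell$ fraction of the constraints, so our choice involves a bad cell with probability at most $\frac14$.

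Thus, for at least half of the choices, there is a satisfying assignment among the items from which Merlin samples, with at most $L$ candidates in each cell. He satisfies an expected fraction of at least $L^{-t}/2=2\varepsilon$ of the constraints. Overall, he satisfies more than an $\varepsilon$ fraction with probability at least $\varepsilon(\gamma-o(1))$. This contradicts $\varepsilon$-soundness. ∎

## 3 Commitments with small overhead

Section 4 saves only a factor of about $\log N$, so we cannot afford the polylogarithmic overhead of applying Theorem 5 directly. We instead apply it to many tiny circuits and to one circuit of sublinear size. Let $\theta=\delta_0/7$.

**Definition 14 (Column games).** A *column game* has a size $k\in[N/\log N,N]$ and a height $R=\log^\kappa N$, where $\kappa\ge1$ is a constant. Each message consists of $m=\Theta(k/R)$ columns of $\hat O(R)$ bits. The test has two parts.

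- For each $j\in[m]$, a circuit of size $\hat O(R)$ maps the $j$-th columns of all messages to an *output* $Y_j$ of $O(\log N)$ bits.
- A circuit $\Psi$ of size $O(m\log^{10}N)$ reads $Y=(Y_1,\dots,Y_m)$.

Merlin *wins* if $\Psi(Y)=1$. He *nearly wins* if $\Psi$ accepts some $Y^*$ that differs from $Y$ in at most $\theta m$ outputs. The game is *complete* if, for 3-colorable $G$, an honest strategy reading at most $k$ oracle bits per round wins w.h.p. It is *sound* if, for other $G$, every strategy nearly wins with probability $o(1)$.

### 3.1 Committing and opening

Let $\mathbb F$ be the field with $R^2$ elements, where $R$ is a power of two. Let $E:\mathbb F^{k/R}\to\mathbb F^m$ be the code of Fact 4(1). To *commit* to a string in $\mathbb F^k$, Merlin splits it into $R$ rows and sends the $R\times m$ matrix of their encodings. An arbitrary matrix *decodes* to a string by moving each row to a nearest codeword.

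Let $y$ be the concatenation of the decodings of $O(1)$ commitments. A *claim* is a statement
$$\Delta\big(Q(y),y_{i_1},y_{i_2},\dots\big)=1,\qquad\text{where }Q(y)=\sum_i(a_iy_i+b_iy_i^3).$$
Here $\Delta$ is a circuit of size at most $N^{1/3}$. The circuit, indices, and coefficients are determined by the challenges so far.

**Lemma 15 (Opening).** *A claim can be checked with one more round and a column test. If the commitments are honest and the claim is true, Merlin can always win. If the claim is false, he nearly wins with probability $o(1)$.*

*Proof.* Stack the commitments into a matrix $U$, and index its rows by a set $H\subseteq\mathbb F$. Arrange $y,a,b$ as matrices with rows indexed by $H$. Let $y_j(X),a_j(X),b_j(X)$ be the polynomials of degree less than $|H|$ that interpolate their $j$-th columns. The polynomial
$$P=\sum_j(a_jy_j+b_jy_j^3)$$
has degree less than $4|H|$ and satisfies $\sum_{h\in H}P(h)=Q(y)$.

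Merlin sends $E(v)$, where $v$ lists the coefficients of $P$ and of each $y_j$ whose column contains a requested entry. Arthur sends uniform $z\in\mathbb F$ and $\xi\in\mathbb F^H$. Let $\beta\in\mathbb F^H$ be the Lagrange coefficients for evaluation at $z$.

The outputs are the entries of the three rows $\beta^{\mathsf T}U$, $\xi^{\mathsf T}U$, and $E(v)$. The circuit $\Psi$ checks that all three are codewords, and reads the first as the encoding of $(y_j(z))_j$. It uses these values to check each polynomial in $v$ at $z$. It then evaluates $\Delta$ on the values supplied by $v$. The size bounds and completeness are immediate.

For soundness, first suppose that some vector in the row span of $U$ has relative distance more than $2\theta$ from the code. Every line in that direction contains at most one point that is $\theta$-close to the code. So $\xi^{\mathsf T}U$ is $\theta$-close with probability at most $1/|\mathbb F|$.

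Otherwise the whole span is $2\theta$-close to the code. Since $6\theta<\delta_0$, the nearest-codeword map is linear on the span. Hence the only codeword that can be $\theta$-close to $\beta^{\mathsf T}U$ encodes the true values $(y_j(z))_j$. Likewise, Merlin's last message fixes the only possible $v$ before $z$ is drawn. If $v$ is truthful, $\Delta$ rejects. If not, it contains a wrong polynomial, which passes the check at $z$ with probability at most $4|H|/|\mathbb F|=o(1)$. ∎

### 3.2 From column games to local games

**Lemma 16.** *For every $r$ there are $r'$ and $t$ such that for every $\varepsilon>0$ there is a $\kappa$ with the following property. A complete and sound $r$-round column game of size $k$ and height $\log^\kappa N$ yields a complete, $5\varepsilon$-sound local game with $r'$ rounds, arity $t$, and length $k\le\ell=\hat O(k)$. The oracle is unchanged.*

*Proof.* **Step 1: tolerating lists.** After each message $U$, insert a round. Arthur sends a uniform $\mathbb F_2$-linear hash $\phi$ from columns to $\log\log N$ bits. Merlin sends a Reed–Solomon encoding $V$ of $(\phi(U_1),\dots,\phi(U_m))$, with $m$ symbols of $O(\log N)$ bits and relative distance $1-o(1)$. Arthur then sends the original challenge.

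Append $\phi(U_j)$ and $V_j$ to $Y_j$, and let $\Psi$ also check that $V$ encodes the hashes. Fast polynomial evaluation keeps $\Psi$ within its size bound.

Now let Merlin send a list of at most $L'$ candidates for every column, where $L'$ is any constant. Say that he *list-wins* if, for some accepted $Y^*$, all but $\theta m/2$ of the outputs $Y_j^*$ arise from some choice of candidates. We claim that this has probability $o(1)$ when $G$ is not 3-colorable.

Fewer than $4L'$ Reed–Solomon codewords agree with the lists for $V$ in half of the columns. Indeed, $4L'$ of them would use $2L'm-o(m)$ distinct list entries. A player of the original game can therefore simulate the inserted round, guess one of these codewords, and send in each column a candidate with the hash that it specifies.

If the simulated Merlin list-wins, all guesses agree with $Y^*$ with probability at least $(4L')^{-r}$. W.h.p. the hash is injective on all but $o(m)$ of the lists for each $U$. When both happen, the original player nearly wins. This proves the claim.

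**Step 2: a local test.** Take $L_0$ from Theorem 5 and a constant $\alpha\le\varepsilon/(2L_0^2)$ with $1/\alpha$ an integer. Take a $d$-regular graph on $[m]$ in which any $\alpha m$ vertices have at least $(1-\theta/2)m$ neighbors. The *bundle* $\bar U_j$ lists the columns of $U$ at the neighbors of $j$. Define $\bar Y_j$ in the same way.

Encode bundles by Fact 4(3), with relative distance $1-\alpha^2/4$. The encodings of $\bar U_j$ have length $R'=\hat O(R)$. Those of $\bar Y_j$ have a length $R''=O(\log N)$ that divides $R'$. By inclusion–exclusion, any string agrees with at most $2/\alpha$ codewords in an $\alpha$ fraction of positions.

Merlin replaces each of his $2r$ messages by the encodings of its bundles. In one further message he supplies the following proofs from Theorem 5.

- An *outer* proof for the concatenated encodings of $\bar Y_1,\dots,\bar Y_m$. Its circuit checks that they encode the bundles of a single accepted $Y$.
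- For each $j$, an *inner* proof for a string of length $R'$. Its $p$-th symbol lists symbol $p$ of each encoded $\bar U_j$ and symbol $p\bmod R''$ of the encoded $\bar Y_j$. Its circuit checks that the string has this form and that the bundled columns produce the bundled outputs.

The inner proofs have total length $\hat O(mR)$. The outer proof has length $O(m\log^{10+c_0}N)$, which is at most $mR$ if $\kappa=11+c_0$. The alphabets, and hence $c_0$, do not depend on $\kappa$.

The test picks $(j,p)$ uniformly. It runs the $j$-th inner decoder at $p$ and the outer decoder at $(j,p\bmod R'')$, and reads position $(j,p)$ of the $2r$ earlier messages. It accepts if neither decoder rejects and all the symbols are consistent. It makes $2r+4$ queries and is complete.

Suppose it accepts with probability at least $3\varepsilon$. Then for an $\varepsilon$ fraction of pairs $(j,p)$, some string in the outer list and some string in the $j$-th inner list are consistent at $p$ with each other and with the messages. By averaging, there is one outer string, encoding an accepted $Y^*$, with the following property. For at least $\alpha m$ values of $j$, a single inner string is consistent with it and with the messages at an $\alpha$ fraction of positions.

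For these $j$, the distance of the code forces the inner string's output bundle to be $\bar Y_j^*$. Each of its column bundles is among the at most $2/\alpha$ bundles that have agreement $\alpha$ with what Merlin sent. Give each column the list of its values in all such bundles, over its $d$ neighbors. These lists have size at most $2d/\alpha$ and are determined when the message is sent. By the expansion property, Merlin list-wins with them. By Step 1, this has probability $o(1)$.

**Step 3: spreading the queries.** Round the test's distribution, within its support, so that it can be sampled with $\log^2N$ bits. This changes acceptance probabilities by $o(1)$.

Choose $\ell=\hat O(k)$ that is at least $k$ and at least twice every message length. A symbol read with probability $\pi$ is written $\lceil\pi\ell/8\rceil$ times, and the test reads a uniform copy. The value $\pi$ is known when the symbol is sent. Every message now fits in length $\ell$, and every position is read with probability at most $8/\ell$.

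Keeping one random copy of each symbol preserves the acceptance probability in expectation. So acceptance at least $4.5\varepsilon$ in the new test would give, with probability at least $\varepsilon$, acceptance at least $3\varepsilon$ in the old one. Thus, if $G$ is not 3-colorable, w.h.p. the new test accepts with probability below $4.5\varepsilon$.

Arthur's last challenge samples $\ell\log N$ constraints from this test, $(\log N)$-wise independently. By Chebyshev's inequality, w.h.p. the satisfied fraction is within $o(1)$ of the acceptance probability.

The number of sampled constraints that read a given position has mean at most $8\log N$. Its factorial moment of order $\log N$ shows that it exceeds $64\log N$ with probability at most $(8/63)^{\log N}\le N^{-2}$. If this happens for any position, we substitute a fixed, evenly spread test that always accepts. Taking $r'=2r+1$ and $t=\max\{2r+4,64\}$ completes the proof. ∎

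**Corollary 17.** *There is a complete, $\frac14$-sound local game that uses no oracle and has length $N\le\ell_0=\hat O(N)$.*

*Proof.* The field $\mathbb F$ contains $\mathbb F_4$. Introduce a variable for each vertex and each edge of $G$. Impose $y_i^3=1$ for every variable, and $y_u+y_v+y_e=0$ for every edge $e=uv$. This system is solvable exactly when $G$ is 3-colorable.

Merlin commits to $y$. Arthur picks a uniform element $\zeta$ of an extension field of size between $N^2$ and $\mathrm{poly}(N)$, and a uniform $\mathbb F$-linear map $\psi$ from that field to $\mathbb F$. The claim is the linear combination of the equations in which the $i$-th has coefficient $\psi(\zeta^i)$. If some equation fails, the claim holds with probability at most $2/N+1/|\mathbb F|$. Apply Lemmas 15 and 16. ∎

## 4 A proof shorter than its witness: Theorem 9

Let $\mathcal G_0$ be the game of Corollary 17, with alphabet $\Gamma$ and arity $t_0$. For any polylogarithmic height, we build a complete and sound column game of size $\hat O(N/\log N)$. Its number of rounds is an absolute constant. Theorem 9 then follows from Lemma 16.

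### 4.1 The game

Cut the messages of $\mathcal G_0$ into *words* of $h=\Theta(\log N)$ symbols, so that a word has $q=|\Gamma|^h=\Theta(N^{0.01})$ possible values. Let
$$\tau=500\log\log N,\qquad k=3\tau\ell_0/h.$$
For each word $i$, of any round, and each value $a\in\Gamma^h$, the oracle has a *block* $\mathcal O_{i,a}$ of $3\tau$ bits. A *tag* is a $\tau$-element subset of $[3\tau]$. A block *matches* a tag if it is 1 on the whole tag.

1. For each round of $\mathcal G_0$, Merlin commits to a tag $c_i$ for each word of that round. Arthur sends the challenge of $\mathcal G_0$. Malformed tags are read as $[\tau]$.
2. Arthur splits the constraints of $\mathcal G_0$ into $\log^4N$ equal parts and selects $\log N$ parts independently. An *occurrence* $o$ is a selected constraint together with one of its $t_0$ coordinates. It refers to a place in some word $i(o)$, and we write $a[o]$ for the symbol that a value $a$ has there. There are $t_0\ell_0/\log^2N$ occurrences, of which $O(\log^3N)$ refer to any one word.
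3. Merlin commits to an assignment for each selected constraint. This gives a symbol $z_o$ for each occurrence. If an assignment is malformed or violates its constraint, all its symbols are read as $\bot$.
4. Split the occurrences into equal groups of size $\Theta(N^{0.3})$. Arthur repeats the following $q^3$ times. He picks a uniform group. He then makes a draw whose options are the triples $(o,a,c)$, where $o$ is in the group, $a\in\Gamma^h$, and $c$ is a tag. The condition is that $\mathcal O_{i(o),a}$ matches $c$.
5. A drawn triple is a *hit* if $c=c_{i(o)}$ and $a[o]=z_o$. Let $A=q\binom{3\tau}{\tau}2^{-\tau}$ and $\nu=q2^{-\tau}/|\Gamma|$. The players use Lemma 15 to check the claim
$$A\cdot(\text{fraction of hits})\ \ge\ \nu+1-\frac1{4t_0}.\tag{1}$$

The honest Merlin computes the honest messages of $\mathcal G_0$, with word values $a_i$. He reads $\mathcal O_{i,a_i}$ and chooses a tag that it matches, if there is one. In step 3 he reports the true symbols.

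Each commitment holds at most $k$ bits, and the honest Merlin reads at most $k$ oracle bits per round. A draw in step 4 has $N^{0.31+o(1)}$ options, and each oracle bit lies in at most an $N^{-0.31+o(1)}$ fraction of its conditions. Statement (1) has a circuit of size $N^{0.03+o(1)}$. So the requirements of Definitions 7 and 14 and of Lemma 15 are met.

### 4.2 Proof of Theorem 9

By Lemma 15, it suffices to show two things. If $G$ is 3-colorable, (1) holds w.h.p. for the honest Merlin. Otherwise, (1) fails w.h.p. for every Merlin. Let
$$n_o=\#\{a:\ a[o]=z_o\text{ and }\mathcal O_{i(o),a}\text{ matches }c_{i(o)}\},$$
and let $\bar n$ be the average of $n_o$ over all occurrences.

**Claim 18.** *W.h.p. the left side of (1) is $\bar n\pm o(1)$.*

*Proof.* The groups are independent of the oracle. By Fact 6, w.h.p. every group has a $(1\pm N^{-0.1})2^{-\tau}$ fraction of valid options. Given such an oracle and the first three steps, the triples are independent, and each is a hit with probability $(1\pm2N^{-0.1})\bar n/A$. Since $\bar n\le q$, the estimate has bias $O(qN^{-0.1})=o(1)$. Its standard deviation is at most $A/q^{3/2}=o(1)$. ∎

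Call a block *seen* if Merlin has read any of its bits by his commitment in step 3. We may assume that he is shown a whole block whenever he reads part of it. He sees at most $N$ blocks. Split $\bar n=\bar n_{\rm seen}+\bar n_{\rm unseen}$ according to which blocks are counted.

Given his view, $\bar n_{\rm unseen}$ is a weighted sum of independent indicators. The weights are $O((\log^5N)/N)$ and sum to at most $q$, so the variance is $o(1)$. The mean is at most $\nu$.

**Completeness.** W.h.p. the honest messages satisfy all constraints of $\mathcal G_0$. In that case $\bar n_{\rm unseen}$ has mean $\nu-2^{-\tau}$. A block has fewer than $\tau$ ones with probability at most $e^{-\tau/6}$, so w.h.p. $\bar n_{\rm seen}=1-o(1)$. By Claim 18, (1) holds w.h.p.

**Soundness.** Among the blocks of word $i$ that Merlin saw before committing to $c_i$, take the first that matches $c_i$, and let $a_i$ be its value. If there is none, choose $a_i$ arbitrarily. Let $X_i$ count all seen blocks of word $i$ that match $c_i$, excluding that first block if it exists.

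**Claim 19 (Tags are binding on average).** $\mathbb E\big[\sum_iX_i\big]=O(N/\log^6N)$.

*Proof.* A block first seen after its word's tag is committed matches with probability $2^{-\tau}$. Such blocks contribute at most $N2^{-\tau}$ in expectation.

Divide the earlier blocks of each word, in the order seen, into batches of $\log^6N$. Say that two blocks *clash* if they have at least $\tau$ common ones. By Hoeffding's inequality, independent blocks clash with probability at most $e^{-\tau/24}\le\log^{-20}N$.

We may sample the contents of a whole batch when it is started, and at most $N$ batches are started. So the expected total number of clashing pairs within batches is at most $N\log^{-8}N$.

Blocks that match the same tag clash. Whichever tag is chosen, the number of matches in a batch is therefore at most one more than its number of clashing pairs. One match per word is excluded from $X_i$. Apart from the first batch of each word, there are at most $N/\log^6N$ batches. The claim follows. ∎

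The values $a_i$ of each round are determined before that round's challenge. They thus define a randomized strategy for $\mathcal G_0$, which simulates the oracle privately. Suppose $G$ is not 3-colorable. Then w.h.p. these values violate at least $\frac34$ of all constraints, and so, by Chebyshev's inequality, at least half of the selected ones.

Each violated selected constraint has an occurrence with $z_o\ne a_{i(o)}[o]$. The seen blocks contribute at most $\mathbf 1[z_o=a_{i(o)}[o]]+X_{i(o)}$ to $n_o$. By Claim 19 and Markov's inequality, w.h.p.
$$\bar n_{\rm seen}\le1-\frac1{2t_0}+O\Big(\frac{\log^5N}N\Big)\sum_iX_i=1-\frac1{2t_0}+o(1).$$
Also $\bar n_{\rm unseen}\le\nu+o(1)$ w.h.p. By Claim 18, (1) fails w.h.p. This proves Theorem 9, and with it Theorems 1 and 2. ∎

## 5 Conclusion

Under randomized ETH, proper agnostic learning of decision trees under the uniform distribution takes time $s^{\tilde\Theta(\log\log s)}$ at constant error. Monotonicity, membership queries, and polynomially larger hypotheses do not change this. Three questions remain.

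1. *Realizable targets at constant error.* Test (1) is statistical, and even the honest prover occasionally fails it. Our targets are therefore only close to small trees. Is constant-error learning faster when $\mathrm{opt}_s=0$?
2. *The exact exponent.* We lose a factor of $(\log\log\log s)^{O(1)}$ in the exponent. Can the bound be improved to $s^{\Omega(\log\log s)}$?
3. *Larger hypotheses.* For hypotheses of unrestricted size, we obtain only a superpolynomial bound. Does the near-tight bound hold for them as well?
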